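\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cj}{\mathcal C}
\newcommand{\Wt}{\mathcal W}
\newcommand{\Mj}{\mathfrak M}
\newcommand{\vv}{\mathbf v}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\Krat}{\mathcal K_{\mathrm{rat}}}

\begin{document}
\title[Polynomial averages without commutativity]{Polynomial ergodic averages without commutativity}
\author{Claude}
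\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the averages of $f(T^mx)g(S^nx)h(R^{P(m,n)}x)$ over $1\le m,n\le N$ converge almost everywhere for three arbitrary measure preserving transformations, whenever $P$ is a binary form involving both variables, for example $P=mn$. The main step is a return times theorem for polynomial orbits that is uniform over all products of bounded weights, each of which misses one variable.
\end{abstract}
\maketitle

\section{Introduction}

Convergence theorems for multiple ergodic averages usually assume an algebraic relation between the transformations. When these generate a nilpotent group, polynomial averages converge in norm \cite{Wa} and are conjectured to converge almost everywhere \cite{BL}. The conjecture is known for commuting transformations and polynomials of distinct degrees \cite{KMT}, \cite{KMPWW}. With no relation at all, even the averages of $f(T^nx)g(S^nx)$ may diverge \cite{Be}, \cite{FLW}. For certain averages in several variables, however, no relation is needed, because they obey inequalities that are valid for all bounded sequences. In this paper we treat polynomial patterns for which the usual inequalities of this kind are false.

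Throughout, $(X,\mu)$ is a Lebesgue probability space, and a \emph{transformation} is an invertible measure preserving map of $X$. The model result is due to Assani.

\begin{theorem}[Assani \cite{As}]\label{assani}
For arbitrary transformations $T,S,R$ and all $f,g,h\in L^\infty(X)$, the averages
$$\frac1{N^2}\sum_{m,n=1}^Nf(T^mx)g(S^nx)h(R^{m+n}x)$$
converge almost everywhere.
\end{theorem}

Chu and Frantzikinakis \cite{CF} extended this to cubes of every dimension, and to iterates $m+p_i(n)$ with $n$ in a range so short that $p_i(n)=o(N)$. See also the survey \cite{Fr} for the problem of convergence without commutativity. Theorem \ref{assani} rests on the elementary inequality
\begin{equation}\label{hankel}
\Big|\frac1{N^2}\sum_{m,n=1}^Na(m)b(n)c(m+n)\Big|\le\sup_\theta\Big|\frac1N\sum_{t=1}^{2N}c(t)e^{2\pi it\theta}\Big|,\qquad |a|,|b|\le1,
\end{equation}
which is applied separately to each orbit. It is natural to ask what happens when the sum $m+n$ is replaced by the product.

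\begin{question}\label{q1}
Do the averages
\begin{equation}\label{avg}
\frac1{N^2}\sum_{m,n=1}^Nf(T^mx)g(S^nx)h(R^{P(m,n)}x)
\end{equation}
converge almost everywhere, for arbitrary $T,S,R$ and bounded $f,g,h$, when $P(m,n)=mn$? For which other forms $P$ is this true?
\end{question}

We know of no earlier answer for $P=mn$, even when $T=S=R$. The obstacle is already visible for the rotation $x\mapsto x+1$ modulo a large prime, with $h$ the Legendre symbol. The Fourier coefficients and the Gowers norms of $h$ are small, yet at $x=0$ we have $h(x+mn)=h(m)h(n)$. So no estimate by such norms can hold orbit by orbit. Starting points like this are rare for each $N$. But a single system can imitate many such rotations, and one must show that the bad points for different $N$ do not fill up the space.

For one function, Bourgain's theory provides this kind of control.

\begin{theorem}[Bourgain \cite{Bo1} for $d=1$; Mirek and Trojan \cite{MT}]\label{mt}
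Let $P\in\Z[n_1,\dots,n_d]$, $1<p<\infty$ and $h\in L^p(X)$. The averages of $h(R^{P(n)}x)$ over $n\in\{1,\dots,N\}^d$ converge almost everywhere, and the associated maximal operator is bounded on $L^p(X)$.
\end{theorem}

In \eqref{avg} nothing ties the first two factors to the orbit of $x$ under $R$. As in the Return Times Theorem \cite{BFKO}, we therefore look for a null set that depends only on $h$.

\begin{question}\label{q2}
Let $R$ be totally ergodic and let $h$ be bounded with mean zero. Is it true that for almost every $x$
$$\sup_{|a|,|b|\le1}\Big|\frac1{N^2}\sum_{m,n=1}^Na(m)b(n)h(R^{mn}x)\Big|\longrightarrow0\,?$$
\end{question}

We settle both questions. The precise statements are in Section \ref{s:main}.

\section{Notation and preliminaries}

We write $[N]=\{1,\dots,N\}$, $e(t)=e^{2\pi it}$, $\E$ for an average over a finite set, and $\Cj$ for complex conjugation. The constants $C$, $c>0$, and those implied by $\lesssim$, may change from line to line. They may depend on the polynomials, directions and exponents under discussion. The top degree homogeneous part of a polynomial $P$ is $P^*$. For a transformation $R$ we put $Rh=h\circ R$, and $\Krat(R)$ is the $\sigma$-algebra generated by the sets invariant under some power $R^q$, $q\ge1$.

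Let $\vv=(v_1,\dots,v_k)$, $k\ge1$, be vectors in $\Z^d$. Denote by $\Wt(\vv)$ the class of products $a_1\cdots a_k$ of functions on $\Z^d$ with $|a_j|\le1$ and $a_j(n+v_j)=a_j(n)$. It is closed under multiplication and conjugation. The \emph{cut norm} is
$$\|F\|_{\vv,N}:=\sup_{w\in\Wt(\vv)}\big|\E_{n\in[N]^d}w(n)F(n)\big|.$$
When $\vv$ consists of the first $k$ coordinate vectors we write $\Wt$ and $\|F\|_{\cut,N}$. In this case, for $z=(n^0,n^1,r)\in\Z^k\times\Z^k\times\Z^{d-k}$ and $\omega\in\{0,1\}^k$, let $z^\omega=(n_1^{\omega_1},\dots,n_k^{\omega_k},r)$. The \emph{box norm} is defined by
$$\|F\|_{\square,N}^{2^k}:=\E_{z\in[N]^{d+k}}\prod_\omega\Cj^{|\omega|}F(z^\omega).$$
It is a seminorm, and the Cauchy--Schwarz and H\"older inequalities give
\begin{equation}\label{cs}
\|F\|_{\cut,N}\le\|F\|_{\square,N}\le\big(\E_{n\in[N]^d}|F(n)|^{2^k}\big)^{2^{-k}}.
\end{equation}

The \emph{major arcs} are the sets
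$$\Mj(W,L):=\{\xi\in\T:|\xi-a/q|\le W/L\text{ for some }a\in\Z,\ 1\le q\le W\}.$$
If $G$ is $1$-bounded on $\Z^m$ and $u\in\Z^m$ is fixed, then
\begin{equation}\label{slice}
\E_{z\in[N]^m}G(z)=\E_{z\in[N]^m}\E_{t\in[K]}G(z+tu)+O(K/N).
\end{equation}
For an integer polynomial $\Gamma$ of degree $D\ge1$, Weyl's inequality says that
\begin{equation}\label{weyl}
\big|\E_{z\in[N]^m}e(\xi\Gamma(z))\big|\ge\delta\quad\Longrightarrow\quad\xi\in\Mj(C\delta^{-C},N^D).
\end{equation}
This is trivial if $\delta N\lesssim1$. Otherwise it follows from the one-variable statement \cite[Lemma 4.4]{GT}, by \eqref{slice} with $K\sim c\delta N$ and $\Gamma^*(u)\ne0$.

A smooth \emph{symbol} $\sum_sc_se(s\xi)$ defines the operator $\sum_sc_sR^s$, both on $X$ and on $\Z$, where $Rg(x)=g(x+1)$. Fix an even smooth $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$. For finite $\Sigma\subset\Q/\Z$, let $\Pi[\Sigma,\sigma]$ be the operator with symbol $\sum_{\theta\in\Sigma}\varphi((\xi-\theta)/\sigma)$. Its kernel is
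\begin{equation}\label{kernel}
c_s=\sigma\widehat\varphi(\sigma s)\sum_{\theta\in\Sigma}e(-\theta s).
\end{equation}
We need the following weak form of the Ionescu--Wainger theorem.

\begin{theorem}[\cite{IW}; see also \cite{MSZ}]\label{iw}
For each $0<\rho<1$ there are finite sets $\Sigma_1\subset\Sigma_2\subset\dots\subset\Q/\Z$ with the following properties for all large $W$. The set $\Sigma_W$ contains all fractions with denominator at most $W$, and only fractions with denominator at most $e^{W^\rho}$. If $m$ is supported in $|\xi|\le\frac12e^{-W^{2\rho}}$ and is a multiplier of norm $O_q(1)$ on $L^q(\R)$ for all $1<q<\infty$, then $\sum_{\theta\in\Sigma_W}m(\xi-\theta)$ is a multiplier of norm $O_{q,\rho}(W^\rho)$ on $\ell^q(\Z)$ for all $1<q<\infty$.
\end{theorem}

For smooth $m$ the same bound holds on $L^q(X)$, by transference \cite{Ca}.

\section{Main results and overview of the proof}\label{s:main}

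Our first theorem answers Question \ref{q1}.

\begin{theorem}\label{main}
Let $P\in\Z[m,n]$ be nonconstant, and either homogeneous or of degree at most $2$. The averages \eqref{avg} converge almost everywhere for all transformations $T,S,R$ and all bounded $f,g,h$ if and only if $P$ depends on both variables.
\end{theorem}

Its main ingredient is the following result, which contains a positive answer to Question \ref{q2}.

\begin{theorem}[Return times in cut norm]\label{return}
Let $P\in\Z[n_1,\dots,n_d]$ and $\vv=(v_1,\dots,v_k)$ satisfy
\begin{equation}\label{nondeg}
\partial_{v_1}\cdots\partial_{v_k}P^*\not\equiv0.
\end{equation}
Let $R$ be a transformation, $1<p\le\infty$, and $h\in L^p(X)$ with $\E(h\,|\,\Krat(R))=0$. Then for almost every $x$
$$\lim_{N\to\infty}\big\|h(R^{P(\cdot)}x)\big\|_{\vv,N}=0.$$
\end{theorem}

For instance, if $R$ is totally ergodic and $A\subset X$ is measurable, then for almost every $x$
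$$\#\{(m,n)\in U\times V:R^{mn}x\in A\}=\mu(A)|U||V|+o(N^2),$$
uniformly in $U,V\subset[N]$. In other words, the return times define a quasirandom graph.

\begin{remark}
For forms and coordinate directions, \eqref{nondeg} is necessary. If it fails, every monomial of $P$ misses one of $n_1,\dots,n_k$. Then $e(\theta P)\in\Wt$ for all $\theta$, and the conclusion is false for an irrational rotation.
\end{remark}

\begin{corollary}\label{many}
Let $P_1,\dots,P_\ell\in\Z[n_1,\dots,n_d]$. Suppose that for each $i$ there is a tuple $\vv$ such that $P_i$ satisfies \eqref{nondeg} and each $P_j$ with $j<i$ is invariant under translation by some entry of $\vv$. Then for arbitrary transformations $T_i$ and bounded $f_i$, the averages
$$\E_{n\in[N]^d}\prod_{i=1}^\ell f_i(T_i^{P_i(n)}x)$$
converge almost everywhere. If all the $T_i$ are totally ergodic, the limit is $\prod_i\int f_i\,d\mu$.
\end{corollary}

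The corollary covers the multiplicative cubes, formed by the $2^d-1$ monomials $\prod_{j\in E}n_j$, $\emptyset\ne E\subset[d]$. One orders the sets $E$ by size and uses the coordinate directions in $E$.

Diagonal forms such as $m^2+n^2$ do not satisfy \eqref{nondeg} for the two coordinate directions, and irrational eigenvalues contribute to their averages. They require a separate argument.

\begin{theorem}\label{additive}
Let $P_1,P_2\in\Z[t]$ be nonconstant, let $R$ be ergodic, and let $h\in L^\infty(X)$ be orthogonal to all eigenfunctions of $R$. Then for almost every $x$
$$\sup_{|a|,|b|\le1}\big|\E_{m,n\in[N]}a(m)b(n)h(R^{P_1(m)+P_2(n)}x)\big|\longrightarrow0.$$
\end{theorem}

\begin{remark}
Our proof gives convergence of \eqref{avg} whenever $P^*$ contains a mixed monomial or $P$ is as in Theorem \ref{additive}. It does not cover inhomogeneous polynomials like $m^3+n^3+mn$, nor averages over rectangles with independent sides.
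\end{remark}

Theorem \ref{return} comes from a maximal inequality on the integers. To state it, suppose that
\begin{equation}\label{coord}
\deg P=D,\qquad \partial_1\cdots\partial_kP^*\not\equiv0,
\end{equation}
and define, on $X$ or on $\Z$,
$$\Phi_Nh(x):=\|h(R^{P(\cdot)}x)\|_{\cut,N},\qquad\B_Nh(x):=\|h(R^{P(\cdot)}x)\|_{\square,N}.$$
With $\Sigma_W$ as in Theorem \ref{iw}, put $\Pi_{W,j}:=\Pi[\Sigma_W,W2^{-jD}]$ and $j(W):=\lceil W^{3\rho}\rceil$.

\begin{theorem}\label{maximal}
Assume \eqref{coord}. There are $2\le p<\infty$ and $\rho>0$ such that for every sufficiently large power of two $W$ and every finitely supported $h$ on $\Z$,
$$\Big\|\sup_{j\ge j(W)}\B_{2^j}(h-\Pi_{W,j}h)\Big\|_{\ell^p}\lesssim W^{-\rho}\|h\|_{\ell^p}.$$
\end{theorem}

Sections \ref{s:approx} and \ref{s:transfer} reduce the other results to Theorems \ref{additive} and \ref{maximal}.

The proof of Theorem \ref{maximal} begins at a single scale. A linearization of $\Phi_N$ is a Radon transform whose weights depend on $x$ in an arbitrary way, so it is not a Fourier multiplier. We show nevertheless that it sees only the major arcs. Section \ref{s:inverse} combines the concatenation theorem of Kravitz, Kuca and Leng \cite{KKL} with the degree lowering method of Peluse and Prendiville \cite{PP}, \cite{Pe}. That method applies because differencing in $x$ keeps the weights in $\Wt$. In Section \ref{s:minor} we convert the outcome into an $\ell^p$ bound, using the Hahn--Banach theorem and $\ell^p$ improving as Krause, Mirek and Tao do in \cite{KMT}.

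Next we pass to all scales. On very narrow major arcs the box norm, unlike the cut norm, has an explicit expansion which shows that it hardly depends on $N$. We are then left with one fixed sublinear operator of small norm, composed with a nested family of multi-frequency projections. Section \ref{s:multi} handles the wider projections by the Rademacher--Menshov argument and the narrower ones by periodicity, a division familiar from the linear theory \cite{Bo1}, \cite{MST}. The estimates are assembled in Section \ref{s:proof}.

For Theorem \ref{additive}, $h$ cannot be localized in frequency. But the fourth power of the box norm is an average of squares of linear polynomial averages, and those can be localized. In Section \ref{s:add} we use this to dominate the box norm at one scale by an average of box norms at a much smaller scale.

\section{Approximation arguments}\label{s:approx}

Here we assume Theorems \ref{return} and \ref{additive}. We use the following consequence of Theorem \ref{mt}: if all but one of the functions in a polynomial average are fixed and bounded, then the choices of the remaining function that give almost everywhere convergence form a closed subspace of $L^2$.

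\begin{proof}[Proof of Corollary \ref{many}]
We use induction on $\ell$, the case $\ell=0$ being trivial. For every $x$, the product of the first $\ell-1$ factors is a bounded multiple of an element of $\Wt(\vv)$, where $\vv$ is the tuple attached to $P_\ell$. By Theorem \ref{return} we may replace $f_\ell$ by $\E(f_\ell\,|\,\Krat(T_\ell))$. If $T_\ell$ is totally ergodic this is the constant $\int f_\ell\,d\mu$, which gives the formula for the limit.

In general, by approximation we may assume that $T_\ell^qf_\ell=f_\ell$ for some $q$. The last factor is then constant on each residue class $r+q\Z^d$. The polynomials $P_i(qn+r)$, $i<\ell$, satisfy the hypothesis of the corollary, so the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $P$ depends on both variables. If $\partial_1\partial_2P^*\not\equiv0$, apply Corollary \ref{many} to $m,n,P$. Otherwise $P=P_1(m)+P_2(n)$ with $P_1,P_2$ nonconstant. By Lesigne's polynomial Wiener--Wintner theorem \cite{Le}, there is a set $X_0$ of full measure on which
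$$\E_{m\in[N]}f(T^mx)e(\theta P_1(m))\quad\text{and}\quad\E_{n\in[N]}g(S^nx)e(\theta P_2(n))$$
converge for all $\theta$. Almost every $R$-ergodic component $\nu$ of $\mu$ has $\nu(X_0)=1$, and it suffices to prove convergence $\nu$-almost everywhere for these $\nu$. If $h$ is an eigenfunction of $(X,\nu,R)$ with eigenvalue $e(\theta)$, then \eqref{avg} is $h(x)$ times the product of the two averages above. Hence convergence holds on the closed span of the eigenfunctions. The projection onto this span is a conditional expectation, so the remaining part of $h$ is bounded, and Theorem \ref{additive} applies to it.

For the converse we use the construction of \cite{Be}, \cite{FLW}. Say $P=P(m)$. Let $T$ be the Bernoulli shift on $\{-1,1\}^\Z$, and let $f(x)=h(x)=x_0$ and $g=1$. Choose a permutation $\pi$ of $\Z$ with $\pi(0)=0$ and $\pi(P(m))=m$ for all large $m$. Choose signs $\varepsilon_j$, with $\varepsilon_0=1$, such that $\E_{m\in[N]}\varepsilon_m$ diverges. Put $(Vx)_j=\varepsilon_{\pi(j)}x_{\pi(j)}$ and $R=V^{-1}TV$. Then $f(T^mx)h(R^{P(m)}x)=\varepsilon_m$ for all large $m$, and \eqref{avg} diverges everywhere.
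\end{proof}

\section{Transfer from the integers}\label{s:transfer}

We show that Theorem \ref{maximal} implies Theorem \ref{return}. By Theorem \ref{mt}, the sublinear operator $\sup_N\|h(R^{P(\cdot)}x)\|_{\vv,N}$ is bounded on $L^p$ for $p>1$. So we may assume that $|h|\le1$.

\subsection{Coordinate directions and dyadic scales}
Assume \eqref{coord}. We claim that
\begin{equation}\label{dyadic}
\B_{2^j}h(x)\to0\quad\text{for almost every }x.
\end{equation}
The kernels of the $\Pi_{W,j}$ are summable, so for finitely many $j$ they can be truncated with arbitrarily small error. Calder\'on's principle \cite{Ca} therefore gives the inequality of Theorem \ref{maximal} on $L^p(X)$. As $W$ is arbitrary, it is enough to show that $\B_{2^j}(\Pi_{W,j}h)\to0$ almost everywhere for fixed $W$.

Since $\E(h\,|\,\Krat(R))=0$, Birkhoff's theorem for the powers of $R$ shows that for almost every $x$ and all rational $\theta$,
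$$\sum_{0\le\pm s\le M}e(-\theta s)h(R^sx)=o(M).$$
By \eqref{kernel} and summation by parts, $\Pi_{W,j}h(R^tx)\to0$ uniformly in $|t|\lesssim2^{jD}$. This range contains $P([2^j]^d)$, and \eqref{dyadic} follows.

\subsection{The general case}
For $a\ge1$ and $r\in\{1-a,\dots,0\}^d$ put
$$P_{a,r}(t,n):=P(an+r+t_1v_1+\dots+t_kv_k),\qquad(t,n)\in\Z^{k+d}.$$
By \eqref{nondeg}, this polynomial satisfies \eqref{coord}. The same substitution takes $\Wt(\vv)$ into $\Wt$. Translating $[aN]^d$ by $\sum t_iv_i$ with $t\in[N]^k$ changes a bounded average by $O(1/a)$, so
$$\|h(R^{P(\cdot)}x)\|_{\vv,aN}\le\max_r\|h(R^{P_{a,r}(\cdot)}x)\|_{\square,N}+O(1/a).$$
Fix an integer $A$. Every large integer is within a factor $1+1/A$ of some $a2^j$ with $A\le a<2A$. By \eqref{dyadic}, the upper limit of $\|h(R^{P(\cdot)}x)\|_{\vv,N}$ is $O(1/A)$ almost everywhere. Now let $A\to\infty$.\qed

\section{An inverse theorem}\label{s:inverse}

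In Sections \ref{s:inverse}--\ref{s:proof} we work on $\Z$ and assume \eqref{coord}. Put $L=N^D$. A function is \emph{local} if it is $1$-bounded and supported in an interval of length $O(L)$. In this section $0<\delta<1/2$ and $N\ge C\delta^{-C}$.

\begin{proposition}\label{inverse}
If $g$ is local and $\sum_x\B_Ng(x)\ge\delta L$, then
$$\Big|\sum_yg(y)e(\theta y)\Big|\gtrsim\delta^CL\quad\text{for some }\theta\in\Mj(C\delta^{-C},L).$$
\end{proposition}

Write $\Delta_uF(y)=F(y+u)\overline{F(y)}$, and $\Delta_u=\Delta_{u_1}\cdots\Delta_{u_s}$ for $u\in\Z^s$. The Gowers norm is given by $\|F\|_{U^s}^{2^s}=\sum_{u\in\Z^s}\sum_y\Delta_uF(y)$. For finite sets $E_1,\dots,E_s\subset\Z$ let
$$\|F\|_{E_1,\dots,E_s}^{2^s}:=\E_{u,u'\in E_1\times\dots\times E_s}\sum_y\Delta_{u-u'}F(y).$$
When $s\ge2$,
\begin{equation}\label{boxU}
\|F\|_{E_1,\dots,E_s}^{2^s}\le(|E_1|\cdots|E_s|)^{-1}\|F\|_{U^s}^{2^s}.
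\end{equation}
Indeed, each value of $u_i-u_i'$ has probability at most $1/|E_i|$, and its contribution is a sum of squares because of the averaging in another coordinate. So we may pass to counting measure in one coordinate after another.

We use the following special case of \cite[Theorem 1.6]{KKL}.

\begin{theorem}[Kravitz, Kuca and Leng]\label{kkl}
Given $D$ and $\ell$ there are $s$ and $C$ with the following property. Let $p_1,\dots,p_\ell\in\Z[t]$ have degree $D$, distinct leading coefficients $\beta_i$, and all coefficients bounded by $V$. Let $C\delta^{-C}\le K\le(M/V)^{1/D}$, and let $f_0,\dots,f_\ell$ be $1$-bounded and supported in $[M]$. If
$$\Big|\sum_x\E_{t\in[K]}f_0(x)\prod_{i=1}^\ell f_i(x+p_i(t))\Big|\ge\delta M,$$
then $\|f_0\|_{E_1,\dots,E_s}^{2^s}\ge\delta^CM/C$, where each $E_j$ is one of the progressions $\beta_i\cdot\{-K^D,\dots,K^D\}$.
\end{theorem}

By the Cauchy--Schwarz inequality a set $E_j$ may be repeated, so we take $s\ge2$. Define
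$$\Lambda((g_\omega)):=\sum_x\E_{z\in[N]^{d+k}}\prod_{\omega\in\{0,1\}^k}g_\omega(x+P(z^\omega)).$$

\begin{lemma}\label{gowers}
Suppose that all $g_\omega$ are $1$-bounded, $g_{\omega_0}$ is local, and $|\Lambda((g_\omega))|\ge\delta L$. Then $\|g_{\omega_0}\|_{U^s}^{2^s}\gtrsim\delta^CL^{s+1}$.
\end{lemma}

\begin{proof}
The form $P^*$ depends on each of $n_1,\dots,n_k$, so the forms $z\mapsto P^*(z^\omega)$ are distinct. Fix $u\in\Z^{d+k}$ at which they take distinct values. Apply \eqref{slice} with $K\sim c\delta N$, choose the best $z$, and shift $x$. We obtain
$$\Big|\sum_x\E_{t\in[K]}\,g_{\omega_0}(x)\prod_{\omega\ne\omega_0}g_\omega(x+p_\omega(t))\Big|\gtrsim\delta L,$$
where $p_\omega(t)=P((z+tu)^\omega)-P((z+tu)^{\omega_0})$. These polynomials have degree $D$ and distinct leading coefficients of size $O(1)$, and they are $O(L)$ on $[K]$. So we may restrict all the functions to one interval of length $O(L)$.

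Now replace each function by the sum of $J$ of its translates, spaced $CL$ apart. This multiplies both the sum above and $\|g_{\omega_0}\|_{E_1,\dots,E_s}^{2^s}$ by $J$. For large $J$, Theorem \ref{kkl} applies with $M\sim JL$ and gives $\|g_{\omega_0}\|_{E_1,\dots,E_s}^{2^s}\gtrsim\delta^CL$. Since $|E_j|\gtrsim\delta^DL$, the lemma follows from \eqref{boxU}.
\end{proof}

A \emph{dual function} is a function of the form
\begin{equation}\label{dual}
F(y)=\E_\lambda\E_{n\in[N]^d}\,w^\lambda_{y-P(n)}(n),
\end{equation}
where $\lambda$ runs over a finite set, $w_x^\lambda\in\Wt$, and $w_x^\lambda=0$ for $x$ outside a fixed interval of length $O(L)$. Dual functions are local.

\begin{lemma}\label{coeff}
If $F$ is a dual function and $|\sum_yF(y)e(\theta y)|\ge\delta L$, then $\theta\in\Mj(C\delta^{-C},L)$.
\end{lemma}

\begin{proof}
The sum equals $\E_\lambda\sum_xe(\theta x)\E_nw_x^\lambda(n)e(\theta P(n))$. Hence $\|e(\theta P)\|_{\cut,N}\gtrsim\delta$. By \eqref{cs}, $\E_ze(\theta\Gamma(z))\gtrsim\delta^{2^k}$, where $\Gamma(z)=\sum_\omega(-1)^{|\omega|}P(z^\omega)$. Differentiating $\Gamma$ once in each of $n_1^0,\dots,n_k^0$ gives $(\partial_1\cdots\partial_kP)(z^0)$. So $\Gamma$ has degree exactly $D$ by \eqref{coord}, and \eqref{weyl} applies.
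\end{proof}

\begin{lemma}[Degree lowering]\label{lower}
Let $F$ be a dual function and $r\ge1$. If $\|F\|_{U^{r+2}}^{2^{r+2}}\ge\delta L^{r+3}$, then $\|F\|_{U^{r+1}}^{2^{r+1}}\gtrsim\delta^CL^{r+2}$.
\end{lemma}

\begin{proof}
We have $\sum_{u\in\Z^r}\|\Delta_uF\|_{U^2}^4\ge\delta L^{r+3}$, and only the $u$ in a cube $\mathcal Q$ of side $O(L)$ contribute. Also $\|G\|_{U^2}^4\lesssim L\|\widehat G\|_\infty^2$ for local $G$. Thus there are a set $H\subset\mathcal Q$ with $|H|\gtrsim\delta L^r$ and a map $\phi:\Z^r\to\T$ such that
\begin{equation}\label{large}
\Big|\sum_y\Delta_uF(y)e(\phi(u)y)\Big|\gtrsim\delta L,\qquad u\in H.
\end{equation}
Remove the absolute values with unimodular factors $\gamma(u)$, put $\gamma=0$ outside $H$, and sum over $u$. Write $\bar u=u_1+\dots+u_r$. For fixed $y$, each factor of $\Delta_uF(y)$ other than $F(y+\bar u)$ is independent of some $u_i$. Expand $F(y+\bar u)$ by \eqref{dual}. For fixed $y,\lambda,n$ apply the first inequality of \eqref{cs} in the variable $u\in\mathcal Q$, and then apply H\"older's inequality in $y,\lambda,n$. The result is
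$$\E_{u^0,u^1\in\mathcal Q}\Big(\prod_{\omega\in\{0,1\}^r}\Cj^{|\omega|}\gamma(u^\omega)\Big)\sum_yF_{u^0,u^1}(y)\,e\Big(y\sum_\omega(-1)^{|\omega|}\phi(u^\omega)\Big)\gtrsim\delta^CL.$$
Here $u^\omega=(u_1^{\omega_1},\dots,u_r^{\omega_r})$, and $F_{u^0,u^1}$ is the dual function with weights
$$\prod_\omega\Cj^{|\omega|}w^\lambda_{x+\bar u^\omega}\in\Wt.$$

By Lemma \ref{coeff}, there are $\gtrsim\delta^CL^{2r}$ pairs $(u^0,u^1)$ for which all $u^\omega$ lie in $H$ and $\sum_\omega(-1)^{|\omega|}\phi(u^\omega)\in\Mj(C\delta^{-C},L)$. Cover these major arcs by $O(\delta^{-C})$ arcs of length $c\delta/L$. By the pigeonhole principle we may fix one of the arcs and also $u^1$. For $\omega\ne0$ the term $\phi(u^\omega)$ is then independent of some $u_i^0$. So for $\gtrsim\delta^CL^r$ elements $u\in H$,
$$|\phi(u)-\psi(u)|\le c\delta/L,\qquad\psi=\psi_1+\dots+\psi_r,$$
where $\psi_i$ does not depend on $u_i$. If $c$ is small, \eqref{large} remains true for these $u$ with $\psi$ in place of $\phi$. Squaring and summing over all $u$ gives
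$$\sum_y\sum_{(u_0,u)\in\Z^{r+1}}\Delta_{(u_0,u)}F(y)\,e(\psi(u)u_0)\gtrsim\delta^CL^{r+2}.$$
For fixed $y$, every factor except $F(y+u_0+\bar u)$, including each $e(\psi_i(u)u_0)$, misses one of the variables $u_0,\dots,u_r$. These variables range over an interval $E$ of length $\sim L$. By \eqref{cs} and H\"older's inequality, $\|F\|_{E,\dots,E}^{2^{r+1}}\gtrsim\delta^CL$. Now use \eqref{boxU}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Start with $g_\omega=\Cj^{|\omega|}g$. Then $\Lambda((g_\omega))=\sum_x(\B_Ng)^{2^k}\gtrsim\delta^{2^k}L$. We will replace the functions $g_\omega$, $\omega\ne0$, one at a time by characters $e(\theta_\omega\,\cdot)$ with $\theta_\omega\in\Mj(C\delta^{-C},L)$, while keeping $|\Lambda|\gtrsim\delta^CL$.

To replace $g_{\omega_0}$, write $\Lambda=\sum_yg_{\omega_0}(y)F(y)$. This $F$ is a dual function. Indeed, let $n=z^{\omega_0}$, let $\lambda$ be the other $k$ coordinates of $z$, and put
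$$w_x^\lambda(n)=\prod_{\omega\ne\omega_0}g_\omega(x+P(z^\omega)).$$
Each factor misses one of $n_1,\dots,n_k$, and the local factor $g_0=g$ confines $x$ to an interval of length $O(L)$. By the Cauchy--Schwarz inequality $\sum_y|F(y)|^2\gtrsim\delta^CL$. This sum is the value of $\Lambda$ with $\overline F$ in position $\omega_0$. Lemma \ref{gowers} and $s-2$ applications of Lemma \ref{lower} give $\|F\|_{U^2}^4\gtrsim\delta^CL^3$. So $|\sum_yF(y)e(\theta y)|\gtrsim\delta^CL$ for some $\theta$, which lies in $\Mj(C\delta^{-C},L)$ by Lemma \ref{coeff}. This is the required replacement.

After the last step, $|\Lambda|\le|\sum_yg(y)e(\theta y)|$ with $\theta=\sum_{\omega\ne0}\theta_\omega\in\Mj(C\delta^{-C},L)$.
\end{proof}

\section{A minor arc estimate}\label{s:minor}

\begin{proposition}\label{minor}
There are $2\le p<\infty$ and $0<c_0<1$ with the following property. If $1\le W\le N$, $g\in\ell^2(\Z)$, and $\widehat g$ vanishes on $\Mj(W,L)$, then
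$$\|\B_Ng\|_p\lesssim W^{-c_0}\|g\|_p.$$
\end{proposition}

\begin{proof}
We will take $p\ge2^{k+1}$, so by \eqref{cs} we may assume that $W$ is large. Let $\delta=W^{-c}$ with $c$ small. Partition $\Z$ into intervals $I$ of length $L$, and put
$$\eta_I(y)=\Big(1+\frac{\operatorname{dist}(y,I)}L\Big)^{-2},\qquad[g]_I=\Big(\frac1L\sum_y\eta_I(y)|g(y)|^p\Big)^{1/p}.$$
Then $\sum_IL[g]_I^p\lesssim\|g\|_p^p$.

\emph{Step 1: the mean of $\Phi_Ng$ on $I$.} Choosing extremal weights for $x\in I$, we have $\sum_{x\in I}\Phi_Ng(x)=\sum_yF(y)g(y)$ for a dual function $F$. For every $g'$ it satisfies $|\sum_yF(y)g'(y)|\le\sum_x\B_Ng'(x)$. Let $\chi$ be a smooth cutoff adapted to an interval $J\supset I$ of length $O(L)$, with $\chi=1$ on the support of $F$. We claim that on $J$
\begin{equation}\label{hb}
F=F_1+F_2,\qquad F_1(y)=\int e(\theta y)\,d\nu(\theta),\qquad\sum_{y\in J}|F_2(y)|\le\delta L,
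\end{equation}
where $\nu$ is a complex measure on $\Mj(W/2,L)$ of total variation at most $A=C\delta^{-C}$.

The functions of this form make up a compact, convex, balanced subset of $\mathbb C^J$. If $F$ were outside it, a separating functional would give a function $g'$ on $J$ with
$$|g'|\le1,\qquad\Big|\sum Fg'\Big|>\delta L,\qquad\sup_{\theta\in\Mj(W/2,L)}\Big|\sum_yg'(y)e(\theta y)\Big|\le\frac{\delta L}A.$$
As $N\ge W\ge C\delta^{-C}$, this contradicts Proposition \ref{inverse}. The claim follows.

We have $F=\chi F_1+\chi F_2$. Since $|F_2|\lesssim\delta^{-C}$, H\"older's inequality gives
$$\Big|\sum\chi F_2g\Big|\lesssim\delta^{1-C/p}L[g]_I\le\delta^{1/2}L[g]_I,$$
provided that $p$ is large. We fix such a $p$. Next let $\chi_0=\Pi[\{0\},W/(4L)]\chi$. By \eqref{kernel}, $|\chi-\chi_0|\lesssim W^{-1}\eta_I$. For $\theta\in\Mj(W/2,L)$ we have $\sum_y\chi_0(y)e(\theta y)g(y)=0$, because $\widehat g$ vanishes within $W/(2L)$ of $-\theta$. Therefore $|\sum\chi F_1g|\lesssim AW^{-1}L[g]_I$. Altogether,
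\begin{equation}\label{mean}
\E_{x\in I}\Phi_Ng(x)\lesssim W^{-c}[g]_I.
\end{equation}

\emph{Step 2: higher moments.} Let $\A_Ng(x)=\E_{n\in[N]^d}g(x+P(n))$. By \eqref{weyl}, the symbol of $\A_N$ exceeds $\varepsilon$ in modulus on a set of measure $O(\varepsilon^{-C}/L)$. So its $L^t(\T)$ norm is $O(L^{-1/t})$ for some finite $t>2$. By the Hausdorff--Young inequality,
$$\|\A_N\|_{\ell^2\to\ell^r}\lesssim L^{1/r-1/2},\qquad1/r=1/2-1/t.$$
On $I$ we have $(\Phi_Ng)^{p/2}\le\A_N(1_J|g|^{p/2})$, after enlarging $J$ by a constant factor. Hence $(\E_{x\in I}(\Phi_Ng)^{pr/2})^{2/(pr)}\lesssim[g]_I$. Since $pr/2>p$, interpolation with \eqref{mean} gives $\E_{x\in I}(\Phi_Ng)^p\lesssim W^{-c}[g]_I^p$. Summing over $I$, we get
\begin{equation}\label{cutminor}
\|\Phi_Ng\|_p\lesssim W^{-c}\|g\|_p.
\end{equation}

\emph{Step 3: the box norm.} Suppose that $\E_{n\in[N]^d}|G(n)|^{2^{k+1}}=1$, and let $G'=G1_{|G|\le\lambda}$ with $\lambda\ge1$. The normalized $L^{2^k}$ norm of $G-G'$ is at most $1/\lambda$. Replacing $G$ by $G'$ at each vertex $\omega\ne0$ gives
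$$\|G\|_{\square,N}^{2^k}\lesssim\lambda^{2^k-1}\|G\|_{\cut,N}+\lambda^{-1}.$$
Optimize in $\lambda$ and undo the normalization. With $\kappa=4^{-k}$ we obtain
$$\B_Ng\lesssim(\Phi_Ng)^\kappa\big(\A_N|g|^{2^{k+1}}\big)^{(1-\kappa)/2^{k+1}}.$$
The proposition follows from H\"older's inequality and \eqref{cutminor}.
\end{proof}

\section{A multi-frequency lemma for box norms}\label{s:multi}

Fix $p$ and $c_0$ as in Proposition \ref{minor}, and use Theorem \ref{iw} with $\rho=c_0/10$. Let $W$ be a large power of two. In this section all widths $\sigma$ are powers of two not exceeding $\frac14e^{-W^{2\rho}}$.

\begin{lemma}\label{orth}
Let $\Sigma$ be $\Sigma_W$, $\Sigma_{W/2}$ or $\Sigma_W\setminus\Sigma_{W/2}$. For widths $\sigma_0>\sigma_1>\cdots$,
$$\|\Pi[\Sigma,\sigma_0]h\|_p^p+\sum_i\|(\Pi[\Sigma,\sigma_i]-\Pi[\Sigma,\sigma_{i+1}])h\|_p^p\lesssim W^{\rho p}\|h\|_p^p.$$
\end{lemma}

\begin{proof}
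Finite sums $\sum_i\pm(\varphi(\xi/\sigma_i)-\varphi(\xi/\sigma_{i+1}))$ satisfy the Mikhlin condition uniformly. Apply Theorem \ref{iw} and Khintchine's inequality, and use $p\ge2$. The third case is the difference of the first two.
\end{proof}

\begin{lemma}\label{multi}
Let $\Sigma=\Sigma_W\setminus\Sigma_{W/2}$, and fix $N$ and $\sigma_0$. Suppose that $\|\B_Ng\|_p\le\eta\|g\|_p$ for all $g\in\ell^2$ with $\widehat g$ supported in $\Sigma+[-2\sigma_0,2\sigma_0]$. Then for finitely supported $h$,
$$\Big\|\sup_{\sigma\le\sigma_0}\B_N(\Pi[\Sigma,\sigma]h)\Big\|_p\lesssim W^{2\rho}\eta\|h\|_p.$$
\end{lemma}

\begin{proof}
Let $Q=\lfloor e^{W^\rho}\rfloor!$, which is a common denominator for $\Sigma$. Put $\sigma_u=2^{-u}\sigma_0$ and $g_u=\Pi[\Sigma,\sigma_u]h$. Choose $U=2^m$ with $m\lesssim W^\rho$ and $\sigma_U\le1/(8Q)$.

For $u\le U$, the interval $[0,u)$ is a union of dyadic intervals of distinct lengths. Since $\B_N$ is sublinear,
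$$\max_{u\le U}\B_Ng_u\le\B_Ng_0+\sum_{l=0}^m\Big(\sum_{0\le i<2^{m-l}}\B_N\big(g_{(i+1)2^l}-g_{i2^l}\big)^p\Big)^{1/p}.$$
By the hypothesis and Lemma \ref{orth}, each of these $m+2$ terms has norm $O(W^\rho\eta\|h\|_p)$.

For $u>U$, a comparison of symbols shows that $g_u=\Pi[Q^{-1}\Z/\Z,\sigma_u]g_U$. The operator $\B_N$ commutes with translations, so \eqref{kernel} gives
$$\B_Ng_u(x)\le\sum_{s\in\Z}Q\sigma_u|\widehat\varphi(Q\sigma_us)|\,\B_Ng_U(x+Qs).$$
The right side is dominated by the Hardy--Littlewood maximal function of $\B_Ng_U$ along $x+Q\Z$. Its norm is $O(W^\rho\eta\|h\|_p)$.
\end{proof}

\section{Proof of Theorem \ref{maximal}}\label{s:proof}

Write $L_j=2^{jD}$. We first prove that for large dyadic $W$,
\begin{equation}\label{level}
\Big\|\sup_{j\ge j(W)}\B_{2^j}\big((\Pi_{W,j}-\Pi_{W/2,j})h\big)\Big\|_p\lesssim W^{-7\rho}\|h\|_p.
\end{equation}
Let $\tau$ be the largest power of two not exceeding $\frac14e^{-W^{2\rho}}$. For $j\ge j(W)$ we have $W\le2^j$ and $W/L_j\le\tau$. The points of $\Sigma_W$ are $e^{-2W^\rho}$-separated, so the arcs of radius $2\tau$ around them are disjoint. Put $\Sigma=\Sigma_W\setminus\Sigma_{W/2}$ and split $\Pi_{W,j}-\Pi_{W/2,j}=S_j+V_j$, where
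\begin{align*}
S_j&=\Pi[\Sigma,\tau/L_j],\\
V_j&=\big(\Pi_{W,j}-\Pi[\Sigma_W,\tau/L_j]\big)-\big(\Pi_{W/2,j}-\Pi[\Sigma_{W/2},\tau/L_j]\big).
\end{align*}
The symbols of $S_j$ and $V_j$ vanish on $\Mj(W/2,L_j)$.

\subsection{The estimate for $V_j$}
Divide the indices $j$ into residue classes modulo $1+\log_2(W/\tau)\lesssim W^{2\rho}$. Within one class the intervals $[\tau/L_j,W/L_j]$ are disjoint, so Lemma \ref{orth} applies to each of the two brackets. With Proposition \ref{minor} this gives
$$\Big\|\sup_j\B_{2^j}(V_jh)\Big\|_p\lesssim W^{-10\rho}\Big(\sum_j\|V_jh\|_p^p\Big)^{1/p}\lesssim W^{-7\rho}\|h\|_p.$$

\subsection{The estimate for $S_j$}
Let $N_0=2^{j(W)}$, and let $\mathsf M$ be the Hardy--Littlewood maximal operator. We claim that
\begin{equation}\label{freeze}
\B_{2^j}(S_jh)\le\B_{N_0}(S_jh)+O(W^{-1}\mathsf Mh),\qquad j\ge j(W).
\end{equation}
Put $g_\theta=\Pi[\{\theta\},\tau/L_j]h$. By \eqref{kernel}, $|g_\theta|\lesssim\mathsf Mh$, and
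$$g_\theta(x+t)=e(\theta t)g_\theta(x)+O(\tau\mathsf Mh(x)),\qquad|t|\lesssim L_j.$$
As $|\Sigma|\le e^{2W^\rho}$, for $n\in[2^j]^d$ we get
$$S_jh(x+P(n))=F_x(n)+O(W^{-1}\mathsf Mh(x)),\qquad F_x(n):=\sum_{\theta\in\Sigma}g_\theta(x)e(\theta P(n)).$$
Expand $\|F_x\|_{\square,N}^{2^k}$ as a sum over tuples $(\theta_\omega)\in\Sigma^{2^k}$. For each tuple, the exponential $e(\sum_\omega(-1)^{|\omega|}\theta_\omega P(z^\omega))$ has a period at most $e^{2^kW^\rho}$ in every variable. For $N\ge N_0$, its average over $[N]^{d+k}$ therefore differs from its mean value by $O(e^{2^kW^\rho}/N_0)$. Consequently
$$\big|\|F_x\|_{\square,2^j}-\|F_x\|_{\square,N_0}\big|\lesssim e^{3W^\rho}N_0^{-2^{-k}}\mathsf Mh(x)\lesssim W^{-1}\mathsf Mh(x).$$
This proves \eqref{freeze}.

By Proposition \ref{minor}, Lemma \ref{multi} applies with $N=N_0$, $\sigma_0=\tau/L_{j(W)}$ and $\eta\lesssim W^{-10\rho}$. Together with \eqref{freeze}, it bounds the contribution of the $S_j$ by $O(W^{-8\rho}\|h\|_p)$. This completes the proof of \eqref{level}.

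\subsection{Summation}
For $j\ge j(W)$ let $W_j$ be the largest power of two with $j(W_j)\le j$, so that $W_j^{3\rho}\sim j$. Then
$$1-\Pi_{W,j}=(1-\Pi_{W_j,j})+\sum_{\substack{W<W'\le W_j\\W'\text{ dyadic}}}(\Pi_{W',j}-\Pi_{W'/2,j}).$$
By \eqref{level}, the sum contributes $O(W^{-7\rho}\|h\|_p)$. The symbol of $1-\Pi_{W_j,j}$ vanishes on $\Mj(W_j,L_j)$. So Proposition \ref{minor} and Theorem \ref{iw} give
$$\sum_{j\ge j(W)}\|\B_{2^j}(h-\Pi_{W_j,j}h)\|_p\lesssim\sum_{j\ge j(W)}j^{-3}\|h\|_p\lesssim W^{-6\rho}\|h\|_p.$$
Theorem \ref{maximal} follows.\qed

\section{Proof of Theorem \ref{additive}}\label{s:add}

We now work on $X$ and assume that $|h|\le1$. For $l=1,2$ let $\alpha_lt^{D_l}$ be the leading term of $P_l$, and put $\A_N^l=\E_{n\in[N]}R^{P_l(n)}$. With $H^l_{n,n'}=R^{P_l(n)}h\cdot R^{P_l(n')}\overline h$, define
\begin{equation}\label{two}
\Psi_{M,N}:=\E_{n,n'\in[N]}\big|\A_M^1H^2_{n,n'}\big|^2=\E_{m,m'\in[M]}\big|\A_N^2H^1_{m,m'}\big|^2.
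\end{equation}
The two expressions agree, as one sees by expanding the squares. Moreover $\Psi_N(x):=\Psi_{N,N}(x)$ is the fourth power of the box norm of $h(R^{P_1(m)+P_2(n)}x)$. The cut norm on $[N]^2$ is at most four times the cut norm on the next dyadic square. So it suffices to show that $\Psi_N\to0$ almost everywhere along powers of two.

\subsection{Convergence in norm}
Fix integers $w$ and $K$, and put $Q=w!$ and $\mathcal D=\E_{t\in[K]}R^{Qt}$. On $\Mj(w,N^{D_l})$ the symbol of $\mathcal D$ tends uniformly to $1$ as $N\to\infty$. By \eqref{weyl} and the spectral theorem,
$$\|\A_N^lH\|_2^2\le\|\mathcal DH\|_2^2+O(w^{-c})$$
for $|H|\le1$ and large $N$. Apply this in both variables, exchanging their roles as in \eqref{two}. We find
$$\limsup_{N\to\infty}\int\Psi_N\,d\mu\le\int\big\|h(R^{Q(m+n)}x)\big\|_{\square,K}^4\,d\mu(x)+O(w^{-c}).$$
The integrand is at most the corresponding cut norm. By Bourgain's uniform Wiener--Wintner theorem \cite{Bo2}, $\sup_\theta|\E_{t\in[K]}e(t\theta)h(R^tx)|\to0$ almost everywhere. The same holds along multiples of $Q$, since $1_{Q\Z}$ is an average of characters. So by \eqref{hankel} the integral tends to zero as $K\to\infty$. Letting $w\to\infty$ and using $0\le\Psi_N\le1$, we get
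\begin{equation}\label{norm}
\|\Psi_N\|_2\to0.
\end{equation}

\subsection{Comparison of two scales}
Let $C_1$ be a large integer, $N_i=2^{2^i}$ and $Q_i=(i^{C_1})!$. Define
$$t_l(s)=t_{l,N,i}(s):=Q_i\Big\lfloor\frac{\alpha_l(Ns)^{D_l}}{Q_i}\Big\rfloor,\qquad K_{N,i}:=\int_0^1\!\!\int_0^1R^{t_1(s)+t_2(s')}\,ds\,ds'.$$
For $s$ uniform on $[0,1]$, the variable $(Ns)^{D_l}$ has a nonincreasing density. So the law of $t_l(s)$ is a mixture of uniform distributions on initial segments of $\{0,Q_i,2Q_i,\dots\}$ or of $\{-Q_i,-2Q_i,\dots\}$. By the maximal ergodic theorem, $K_i^*f:=\sup_NK_{N,i}|f|$ is bounded on $L^2$ uniformly in $i$.

\begin{lemma}\label{compare}
For large $i$ there is a function $\varepsilon_i\ge0$ with $\|\varepsilon_i\|_2\lesssim i^{-2}$ such that
$$\Psi_N\le K_{N,i}\Psi_{N_i}+\varepsilon_i\quad\text{for all dyadic }N\in[N_{i+1},N_{i+2}].$$
\end{lemma}

\begin{proof}
Write $M=N_i$, $Q=Q_i$, $\sigma=M^{-1/2}$ and $W=2^{C_1i}$, so that $M^2\le N\le M^4$. Use Theorem \ref{iw} with $\rho=1/(4C_1)$, and put
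$$\Pi=\Pi[\Sigma_W,\sigma/4],\qquad\Omega=(\Sigma_W-\Sigma_W)\cup(Q^{-1}\Z/\Z).$$
All denominators in $\Omega$ are $M^{o(1)}$, so the arcs of radius $2\sigma$ around $\Omega$ are disjoint.

\emph{Twisted shifts.} For $t\in\Z$ let $U^t$ have symbol $\sum_{\theta\in\Omega}\varphi((\xi-\theta)/\sigma)e((\xi-\theta)t)$. It is a contraction on $L^2$ and preserves real functions. It corresponds to translation in the real variable of the adelic model of \cite{KMT}. On functions with spectrum in $\theta+[-\sigma,\sigma]$, $\theta\in\Omega$, it acts as $e(-\theta t)R^t$.

Call a bounded function $f$ \emph{major} if its spectrum lies in $\Sigma_W+[-\sigma/2,\sigma/2]$. Such an $f$ is the sum of the bounded functions $f_\theta=\Pi[\{\theta\},\sigma]f$, $\theta\in\Sigma_W$. The product $f_\theta\overline{f_{\theta'}}$ has spectrum in $\theta-\theta'+[-\sigma,\sigma]$. Therefore $U^tf$ is major, and
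\begin{equation}\label{mult}
U^t|f|^2=|U^tf|^2.
\end{equation}
Also $U^tU^{t'}=U^{t+t'}$ on $f$ and on $|f|^2$. Let $\Lambda_l=\Lambda_{l,N}:=\int_0^1U^{t_l(s)}ds$. Although $\Lambda_l$ need not be a positive operator, \eqref{mult} and the Cauchy--Schwarz inequality give, for major $f$,
\begin{equation}\label{jensen}
|\Lambda_1f|^2\le\Lambda_1|f|^2,\qquad\Lambda_1|\Lambda_2f|^2=\int_0^1\Big|\int_0^1U^{t_1(s)+t_2(s')}f\,ds'\Big|^2ds\le\Lambda_1\Lambda_2|f|^2.
\end{equation}

\emph{Major arc approximation.} We claim that
\begin{equation}\label{approx}
\|\A_M^l-\Pi\A_M^l\|_{L^4\to L^4}+\|\A_N^l-\Lambda_l\Pi\A_M^l\|_{L^4\to L^4}\lesssim2^{-3i}.
\end{equation}
By Theorem \ref{iw}, applied to $\varphi(4\xi/\sigma)e(t\xi)$, both operators have norm $O(W^\rho)$ on $L^8$. For $C_1$ large it is thus enough to show that their symbols are $O(W^{-c})$, with $c$ independent of $C_1$. By \eqref{weyl} this is true for $(1-\Pi)\A_M^l$ and $(1-\Pi)\A_N^l$.

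Let $m_N$ be the symbol of $\A_N^l$ and $I_l(u)=\int_0^1e(\alpha_lus^{D_l})ds$. Consider $\xi=\theta+\beta$ with $\theta=a/q\in\Sigma_W$ and $|\beta|\le\sigma/2$. There the symbol of $\Lambda_l$ is $I_l(N^{D_l}\beta)+O(Q\sigma)$. It remains to check that
$$m_N(\xi)=m_M(\xi)I_l(N^{D_l}\beta)+O(M^{-c}).$$
Suppose first that $|\beta|\le M^{1/4}N^{-D_l}$, and let $G=\E_{n\in[q]}e(\theta P_l(n))$. Splitting into residue classes modulo $q$ gives
$$m_N(\xi)=GI_l(N^{D_l}\beta)+O(qM^{1/4}/N),\qquad m_M(\xi)=G+O(q/M+M^{-3/4}).$$
Otherwise $I_l(N^{D_l}\beta)=O(M^{-c})$ by van der Corput's lemma. In this case $\xi\notin\Mj(M^{1/8},N^{D_l})$, because no fraction other than $\theta$ with denominator at most $M^{1/8}$ lies within $\sigma$ of $\theta$. So $m_N(\xi)=O(M^{-c})$ by \eqref{weyl}. This proves \eqref{approx}.

Write $\approx$ for equality up to an error of $L^2$ norm $O(2^{-3i})$. By \eqref{two}, \eqref{jensen} and \eqref{approx},
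\begin{align*}
\Psi_N&\approx\E_{n,n'\in[N]}|\Lambda_1\Pi\A_M^1H^2_{n,n'}|^2\le\Lambda_1\E_{n,n'\in[N]}|\Pi\A_M^1H^2_{n,n'}|^2\approx\Lambda_1\Psi_{M,N},\\
\Lambda_1\Psi_{M,N}&\approx\Lambda_1\E_{m,m'\in[M]}|\Lambda_2\Pi\A_M^2H^1_{m,m'}|^2\\
&\le\Lambda_1\Lambda_2\E_{m,m'\in[M]}|\Pi\A_M^2H^1_{m,m'}|^2\approx\Lambda_1\Lambda_2\Psi_M.
\end{align*}
There are $O(2^i)$ values of $N$, so the moduli of all the errors can be added to $\varepsilon_i$.

\emph{Removing the twist.} Let
$$\Psi'=\E_{n,n'\in[M]}\big|\Pi[Q^{-1}\Z/\Z,\sigma/4]\A_M^1H^2_{n,n'}\big|^2,\qquad r=\Psi_M-\Psi'.$$
The projection here has norm $O(1)$ on $L^\infty$ by \eqref{kernel}, and its symbol is $1$ on $\Mj(i^{C_1},M^{D_1})$. So \eqref{weyl} gives $\|r\|_2\lesssim i^{-3}$ for large $C_1$. The spectrum of $\Psi'$ is within $\sigma$ of $Q^{-1}\Z/\Z$, and hence $U^t\Psi'=R^t\Psi'$ whenever $Q\mid t$. It follows that
$$\Lambda_1\Lambda_2\Psi_M=K_{N,i}\Psi_M-K_{N,i}r+\Lambda_1\Lambda_2r.$$
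Since $\|K_i^*r\|_2\lesssim i^{-3}$, it remains to prove that
\begin{equation}\label{rm}
\Big\|\sup_N|\Lambda_{1,N}\Lambda_{2,N}r|\Big\|_2\lesssim i\|r\|_2.
\end{equation}
Let $D=\max(D_1,D_2)$, and let $E_N$ be the spectral projection onto $\Omega+[-N^{-D},N^{-D}]$. At $\theta+\beta$, with $\theta\in\Omega$ and $|\beta|\le2\sigma$, the symbols of $\Lambda_{1,N}\Lambda_{2,N}$ and $E_N$ differ by
$$O\big(\min\{N^D|\beta|,(N^D|\beta|)^{-1/D}\}+Q\sigma\big).$$
Elsewhere both vanish. The squares of these differences have sum $O(1)$ over our values of $N$. The $E_N$ are $O(2^i)$ nested orthogonal projections, so $\|\sup_N|E_Nr|\|_2\lesssim i\|r\|_2$ by the Rademacher--Menshov inequality. This proves \eqref{rm} and the lemma.
\end{proof}

\subsection{Iteration}

\begin{lemma}\label{compose}
For large $i$ and $N\ge N_{i+2}$, the kernels of $K_{N,i+1}K_{N_{i+1},i}$ and $K_{N,i}$ differ by $O(N_{i+1}^{-1/2})$ in $\ell^1(\Z)$.
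\end{lemma}

\begin{proof}
The factors $l=1,2$ can be treated separately, and we drop the index $l$. Write $Q=Q_i$, $Q'=Q_{i+1}$ and $N'=N_{i+1}$. Let $Y=\alpha(Ns)^D$ and $Y'=\alpha(N's')^D$, with $s,s'$ independent and uniform on $[0,1]$. We must compare the laws of $Q'\lfloor Y/Q'\rfloor+Q\lfloor Y'/Q\rfloor$ and $Q\lfloor Y/Q\rfloor$.

Write $Y'=y+u$ with $y\in Q'\Z$ and $0\le u<Q'$. Since $Q\mid Q'$, the first variable is $Q\lfloor Z/Q\rfloor$, where
$$Z=Q'\lfloor(Y+y)/Q'\rfloor+u.$$
The density of $|Y|$ is nonincreasing, so a shift by $b$ changes the law of $Y$ by $O(|b|^{1/D}/N)$ in total variation. The same holds for $Y'$ with $N'$ in place of $N$. Conditioning on $Y'$, we may thus delete $y$ at a cost $O(N'/N)$. We may then replace $u$ by a uniform variable on $[0,Q')$ at a cost $O(Q'/N')$. After these changes the density of $Z$ is that of $Y$ averaged over intervals of length $Q'$, and the two laws differ by $O(Q'/N)$. The lemma follows because $N\ge N'^2$ and $Q'=N'^{o(1)}$.
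\end{proof}

Since $0\le\Psi_{N_i}\le1$, Lemmas \ref{compare} and \ref{compose} give, for $N\ge N_{i+2}$,
$$K_{N,i+1}\Psi_{N_{i+1}}\le K_{N,i}\Psi_{N_i}+K_{i+1}^*\varepsilon_i+O(N_{i+1}^{-1/2}).$$
Fix a large $i_0$. Given a dyadic $N\ge N_{i_0+1}$, apply Lemma \ref{compare} once and then this inequality repeatedly, until the index reaches $i_0$. We obtain
$$\sup_{\substack{N\ge N_{i_0+1}\\N\text{ dyadic}}}\Psi_N\le K_{i_0}^*\Psi_{N_{i_0}}+\sum_{i\ge i_0}\big(\varepsilon_i+K_{i+1}^*\varepsilon_i+CN_{i+1}^{-1/2}\big).$$
The right side has $L^2$ norm $O(\|\Psi_{N_{i_0}}\|_2+1/i_0)$, which tends to zero by \eqref{norm}. Hence $\Psi_N\to0$ almost everywhere along powers of two. This proves Theorem \ref{additive}, and with it Theorem \ref{main}.\qed

\end{document}
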